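# A dichotomy for bricks: logarithmic growth or strict wildness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We settle the analogue of Drozd's tame–wild dichotomy for bricks. The literal analogue is false: a 12-dimensional algebra is neither brick-tame nor strictly wild. A sharp replacement holds for every finite-dimensional algebra over an algebraically closed field. Either the algebra is strictly wild, or its bricks of dimension $d$ depend on at most $\log_2 d$ parameters. In the second case the algebra is $E$-tame, and every component of every moduli space of stable modules is a point or a rational curve.

## 1. Introduction

Let $A$ be a finite-dimensional algebra over an algebraically closed field $k$ of any characteristic. Modules are finite-dimensional. A *brick* is a module with endomorphism ring $k$. The bricks form an open subset $\operatorname{brick}_d(A)$ of the variety of $A$-module structures on $k^d$, and their $\mathrm{GL}_d$-orbits have dimension $d^2-1$. So their number of parameters is
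$$b_A(d)=\dim\operatorname{brick}_d(A)-(d^2-1),$$
with the convention $\dim\emptyset=-\infty$.

The algebra is *brick-tame* if, in each dimension, almost all bricks lie in finitely many one-parameter families. This implies $b_A(d)\le 1$. It is *strictly wild* if some $A$-$k\langle x,y\rangle$-bimodule, free of finite rank over $k\langle x,y\rangle$, induces a fully faithful functor on finite-dimensional modules.

### Previous results

Drozd [Dr] proved that every algebra is tame or wild. Brick-tameness was introduced by Bodnarchuk and Drozd [BD] and studied for algebras by Carroll and Chindris [CC]. The latter observed that a strictly wild algebra is not brick-tame [CC, Remark 1].

The converse would be Drozd's theorem for bricks. It is known in classes where wild implies strictly wild: path algebras [SS, XVIII.4], strongly simply connected algebras [BPS], and most blocks of Hecke algebras of type A [Sp]. To my knowledge it was open in general, and no general gap in the growth of $b_A$ was known. See [MP1] for a survey.

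Two results are closest to our Theorem C. Tame algebras, and more generally generically $\tau$-reduced tame algebras, are $E$-tame [Pf, Proposition 6.4]. Mousavand and Paquette [MP2] recently proved that an algebra is $E$-finite if and only if all its moduli spaces of stable modules are finite.

### New results

**Theorem A.** *Exactly one of the following holds.*

1. *$b_A(d)\le\log_2 d$ for all $d$.*
2. *$A$ is strictly wild, and there is $m$ with $b_A(mn)\ge n^2+1$ for all $n\ge1$.*

**Theorem B.** *For every $n\ge1$ there is an algebra $A_n$ with two simple modules such that*
$$\max_d b_{A_n}(d)=b_{A_n}(2^n)=n.$$
*Thus the bound in Theorem A is attained at every power of $2$. For $n\ge2$, the algebra $A_n$ is neither brick-tame nor strictly wild. The algebra $A_2$ has dimension $12$.*

For stable modules, the one-parameter bound does hold.

**Theorem C.** *The following conditions are equivalent, and they hold whenever $A$ is not strictly wild.*

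1. *Every moduli space of stable $A$-modules has dimension at most one.*
2. *$A$ is $E$-tame.*
3. *Every irreducible component of every moduli space of stable $A$-modules is a point or a rational curve.*

In particular, brick-tame algebras are $E$-tame, and $A_2$ shows that the converse fails.

### Method

Cerulli Irelli, Labardini-Fragoso and Schröer [CLS], building on [CBS], treat an irreducible family of modules as a single object. They evaluate homological invariants at two independent general points, and decompose a family according to the vanishing of these invariants. Our treatment of families of bricks is similar, with filtrations in place of direct sums.

If $A$ is not strictly wild, the modules generically orthogonal to a family form an abelian category (§3). A family that is simple in this category has one parameter (§4). Any other family is filtered by such families, all tied to a single parameter. Fixing that parameter at least halves the length, which gives the logarithm (§5).

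## 2. Preliminaries

Write $\hom=\dim\operatorname{Hom}_A$. Two modules are *orthogonal* if there are no nonzero maps between them in either direction.

A *family* $B=(B_x)_{x\in X}$ is a morphism from an irreducible variety $X$ to a module variety. "For general $x$" means for all $x$ in a dense open subset. The dimensions of $\operatorname{Hom}$ and $\operatorname{Ext}^1$ are upper semicontinuous [CBS, Lemma 4.3]. So if one of these spaces vanishes at one point of $X$, it vanishes at a general point.

For a constructible set $C\subseteq\operatorname{brick}_d(A)$ put
$$p(C)=\dim(\mathrm{GL}_d\cdot C)-(d^2-1).$$
Then $p(C)\le0$ if and only if $C$ meets only finitely many isomorphism classes. For a family of bricks, $p(B)$ denotes $p$ of its image. It is unchanged by pullback along a dominant map of irreducible varieties, which we call *base change*. The theorem on fibre dimensions gives:

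**(P1)** If $R\subseteq T\times\operatorname{brick}_d(A)$ is constructible and $p(R_t)\le m$ for all $t\in T$, then $p(\bigcup_tR_t)\le\dim T+m$.

**(P2)** If all nonempty preimages of orbits under a morphism $X\to\operatorname{brick}_d(A)$ have dimension $e$, then its image has $p=\dim X-e$.

A family of bricks is *moving* if its members are not all isomorphic. Orbits in $\operatorname{brick}_d(A)$ all have the same dimension, so they are closed in it. Hence each isomorphism class occupies a proper closed subset of the base of a moving family.

**Lemma 2.1** (cf. [GLS, Theorem 1.5]). *Let $B$ be a moving family of bricks. For each $x$, the modules $B_x$ and $B_y$ are orthogonal for general $y$.*

*Proof.* Suppose $\operatorname{Hom}(B_x,B_y)\ne0$ for all $y$. Near $y=x$ these spaces have dimension one, so they form a line bundle. A local section equal to the identity at $x$ is invertible near $x$. Then $B_y\cong B_x$ on a dense open set, a contradiction. The other direction is symmetric. ∎

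**Lemma 2.2** (Ringel's simplification [Ri]). *The algebra $A$ is strictly wild in each of the following cases.*

(a) *There are orthogonal bricks $M,N$ with $\dim\operatorname{Ext}^1(M,N)\ge3$.*

(b) *There are pairwise orthogonal bricks $M,N_1,\dots,N_5$ such that all $\operatorname{Ext}^1(M,N_i)$ are nonzero, or all $\operatorname{Ext}^1(N_i,M)$ are nonzero.*

*Proof.* Let $Q$ be the 3-Kronecker quiver in case (a), and the corresponding star with five arms in case (b). Attach the given bricks $X_i$ to its vertices. Attach nonzero extension classes $\xi_\alpha$ to its arrows, linearly independent for parallel arrows. Send a representation $V$ of $Q$ to the extension
$$0\to\bigoplus_{j\text{ sink}}X_j\otimes V_j\to F(V)\to\bigoplus_{i\text{ source}}X_i\otimes V_i\to0$$
with class $\sum\xi_\alpha\otimes V_\alpha$. Fixing cocycles makes $F$ an exact functor, given by a bimodule that is projective over $kQ$.

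By orthogonality, a map $F(V)\to F(V')$ preserves these sequences and is determined by the induced linear maps $V_i\to V_i'$. Compatibility with the extension classes says exactly that these maps form a morphism $V\to V'$. So $F$ is fully faithful. Finally, $kQ$ is strictly wild [SS, XVIII.4]. ∎

A full subcategory is *wide* if it is closed under kernels, cokernels and extensions. For a set $\mathcal S$ of pairwise orthogonal bricks, the category $\operatorname{Filt}\mathcal S$ of modules filtered by members of $\mathcal S$ is wide, and its simple objects are the members of $\mathcal S$ [Ri].

Call a class of modules *constructible* if it meets each module variety in a constructible set. The modules filtered by a given finite sequence of constructible classes form a constructible class, since they are the conjugates of certain block triangular modules. In particular, if $\mathcal S$ is finite, then $\operatorname{Filt}\mathcal S$ is constructible, and so is its class of objects of any given length. Also, the simple objects of a constructible wide subcategory form a constructible class.

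## 3. The category orthogonal to a family

**In §§3–5, $A$ is not strictly wild, and $\mathcal A=\operatorname{Filt}\mathcal S$ for a finite set $\mathcal S$ of pairwise orthogonal bricks.** Subobjects and quotients are taken in $\mathcal A$. The main case is $\mathcal A=\operatorname{mod}A$; the general case is needed for an induction.

For a moving family $B$ of bricks in $\mathcal A$, put
$$\begin{aligned}
\mathcal T&=\{M\in\mathcal A:\operatorname{Hom}(M,B_x)=0\text{ for general }x\},\\
\mathcal F&=\{M\in\mathcal A:\operatorname{Hom}(B_x,M)=0\text{ for general }x\},
\end{aligned}$$
and $\mathcal W=\mathcal W(B)=\mathcal T\cap\mathcal F$.

Both $\mathcal T$ and $\mathcal F$ are closed under extensions and are defined in $\mathcal A$ by open conditions. The class $\mathcal T$ is closed under quotients, and $\mathcal F$ under subobjects. By Lemma 2.1, every $B_x$ lies in $\mathcal W$.

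For $M\in\mathcal A$, let $tM$ be the smallest subobject with $M/tM\in\mathcal F$. Then $\operatorname{Hom}(tM,\mathcal F)=0$. Since $B_x\in\mathcal F$, it follows that $tM\in\mathcal T$.

**Proposition 3.1.**

(a) *If $M\in\mathcal W$, then $\operatorname{Ext}^1(M,B_x)=0=\operatorname{Ext}^1(B_x,M)$ for general $x$.*

(b) *$\mathcal W$ is wide.*

*Proof.* (a) Suppose first that $M$ is a brick. Choose $x_1,\dots,x_5$ successively so that $M,B_{x_1},\dots,B_{x_5}$ are pairwise orthogonal. If one of the two Ext groups were nonzero for all $x$, Lemma 2.2(b) would make $A$ strictly wild.

By induction on dimension, it now suffices to write each nonzero non-brick $M\in\mathcal W$ as an extension of two nonzero objects of $\mathcal W$. We argue as in [DIRRT]. The claim is clear if $M$ is decomposable. Otherwise $M$ has an endomorphism $u\ne0$ with $u^2=0$. Let $N=\operatorname{im}u$, and define $N\subseteq M'\subseteq M$ by $M'/N=t(M/N)$.

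The map $u$ induces a nonzero map from $M/N$ to $M\in\mathcal F$, so $M'\ne M$. Both $N$ and $M'/N$ lie in $\mathcal T$, and $M'\subseteq M$ lies in $\mathcal F$. Thus $M'\in\mathcal W$. The quotient $M/M'$ also lies in $\mathcal T\cap\mathcal F$.

(b) Let $M\to N$ be a map in $\mathcal W$, with image $I$ and kernel $K$. Then $I\in\mathcal W$ and $K\in\mathcal F$. For general $x$, the outer terms of
$$\operatorname{Hom}(M,B_x)\to\operatorname{Hom}(K,B_x)\to\operatorname{Ext}^1(I,B_x)$$
vanish, so $K\in\mathcal T$. Cokernels are treated dually. ∎

## 4. Primitive families have one parameter

Call a moving family $B$ *primitive* if its general member is simple in $\mathcal W(B)$.

**Proposition 4.1.** *A primitive family has $p(B)=1$.*

The proof treats the $B_x$ like skyscraper sheaves on a variety. We construct analogues of line bundles, and then a pencil of divisors.

*Proof.* Shrink $X$ so that every $B_x$ is simple in $\mathcal W$, and let $d=\dim B_x$. For $M\in\mathcal A$ put
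$$h(M)=\min_x\hom(M,B_x).$$
The direct sum of the finitely many members of $\mathcal S$ has $h>0$. Let $r$ be the least positive value of $h$.

Call $I\in\mathcal A$ a *line object* if $h(I)=r$ and every proper quotient of $I$ lies in $\mathcal T$. Every object with $h=r$ has a quotient that is a line object, namely any quotient of least dimension with $h>0$.

**Step 1. A nonzero map between line objects is injective.**

Let $I$ be a line object and $U\subseteq X$ a dense open set. Let $N$ be the common kernel of all maps $I\to B_x$ with $x\in U$. It is the common kernel of finitely many of them, so $N\in\mathcal A$. Since $h(I/N)=r$, we have $N=0$. Thus
$$I\text{ embeds in a finite direct sum of modules }B_x\text{ with }x\in U.\tag{1}$$
As $U$ is arbitrary, every nonzero subobject of a line object has $h>0$. So the image of a nonzero map between line objects cannot be a proper quotient of the source.

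In particular, line objects are bricks, and two line objects of equal dimension are isomorphic or orthogonal.

**Step 2. If $I$ is a line object and $I/K\in\mathcal W$, then $K$ is a line object.**

By Proposition 3.1(a), restriction $\operatorname{Hom}(I,B_x)\to\operatorname{Hom}(K,B_x)$ is bijective for general $x$. So $h(K)=r$. Suppose $h(K/N)>0$. Then $h(K/N)=r$. Hence, for general $x$, every map $K\to B_x$ kills $N$, and so does every map $I\to B_x$. By (1), $N=0$.

**Step 3. Line objects have unbounded dimension.**

Given a line object $I$, use (1) to form an exact sequence
$$0\to I\to\bigoplus_iB_{x_i}\to C\to0.$$
We have $C\in\mathcal T$. Since $\mathcal W$ is wide and $I\notin\mathcal W$, we have $C\notin\mathcal F$. So $\operatorname{Hom}(B_x,C)\ne0$ for all $x$, and therefore $\operatorname{Ext}^1(B_x,I)\ne0$ for general $x$.

Choose a nonsplit sequence $0\to I\to M\to B_x\to0$. Since $B_x\in\mathcal W$, Proposition 3.1(a) gives $h(M)=r$. Let $I'$ be a quotient of $M$ that is a line object.

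The composite $I\to I'$ is nonzero, since otherwise $I'$ would be a quotient of $B_x\in\mathcal T$. It is injective by Step 1. It is not bijective, because the sequence does not split. Thus $\dim I'>\dim I$.

**Step 4. There are line objects $K\subseteq I$ with $I/K\in\mathcal W$ and $\hom(K,I)\ge2$.**

Take a line object $I$ with $\dim I>4d$, and eight pairwise non-isomorphic members of the family. Let $J$ be the direct sum of the first four and $J'$ that of the last four. Choose maps $I\to J$ and $I\to J'$ with all components nonzero.

The image of $I\to J$ is a proper quotient of $I$ and a subobject of $J$, so it lies in $\mathcal W$. In $\mathcal W$ the object $J$ is semisimple and multiplicity-free, so the map is surjective. The same holds for $J'$.

By Step 2, the kernels $K$ and $K'$ are line objects of equal dimension. They are different subobjects of $I$, since $J\not\cong J'$. If $K\cong K'$, this already gives $\hom(K,I)\ge2$. Otherwise $K$ and $K'$ are orthogonal bricks, and there is an exact sequence
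$$0\to\operatorname{Hom}(K,I)\to\operatorname{Hom}(K,J')\to\operatorname{Ext}^1(K,K').$$
The middle term has dimension at least $4$. The last has dimension at most $2$ by Lemma 2.2(a). Again $\hom(K,I)\ge2$.

**Step 5. Conclusion.**

Choose a pencil of nonzero maps $\varphi_\lambda:K\to I$, $\lambda\in\mathbb P^1$, containing the inclusion. They are all injective by Step 1, so their cokernels $J_\lambda$ form a family locally on $\mathbb P^1$. Every $J_\lambda$ is a proper quotient of $I$ and so lies in $\mathcal T$. One of them lies in $\mathcal W$. By openness, the set $\Sigma=\{\lambda:J_\lambda\notin\mathcal W\}$ is finite.

For general $x$ we have
$$\hom(I,B_x)=\hom(K,B_x)=r,\qquad\operatorname{Hom}(J_\lambda,B_x)=0\ \text{ for all }\lambda\in\Sigma.$$
For such $x$, the determinant of $\operatorname{Hom}(\varphi_\lambda,B_x)$ is a binary form of degree $r\ge1$, so it vanishes at some $\lambda$. Then $\operatorname{Hom}(J_\lambda,B_x)\ne0$, and hence $\lambda\notin\Sigma$.

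For fixed $\lambda\notin\Sigma$, each $B_x$ with $\operatorname{Hom}(J_\lambda,B_x)\ne0$ is one of the finitely many composition factors of $J_\lambda$ in $\mathcal W$. By (P1), $p(B)\le1$. Equality holds because $B$ is moving. ∎

## 5. The logarithmic bound

**Lemma 5.1.** *Let $\mathcal V\subseteq\mathcal A$ be a constructible wide subcategory, and $B$ a family of bricks in $\mathcal V$. After a base change, there are families $L_1,\dots,L_s$ over $X$ such that each $B_x$ has a composition series in $\mathcal V$ with successive factors $L_{1,x},\dots,L_{s,x}$, where $L_{1,x}\subseteq B_x$.*

*Join $i$ and $j$ by an edge if $L_{i,x}\cong L_{j,x}$ for all $x$, or if*
$$\operatorname{Ext}^1(L_{i,x},L_{j,x})\oplus\operatorname{Ext}^1(L_{j,x},L_{i,x})\ne0\quad\text{for all }x.$$
*The resulting graph on $\{1,\dots,s\}$ is connected.*

*Proof.* For each sequence of block sizes, consider the pairs $(x,g)\in X\times\mathrm{GL}_d$ such that $g\cdot B_x$ is block upper triangular with diagonal blocks simple in $\mathcal V$. These finitely many constructible sets together map onto $X$. So one of them contains an irreducible locally closed subset that dominates $X$. Use this subset as the new base.

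Suppose the graph is disconnected. For general $x$, the composition factors of $B_x$ then fall into two nonempty classes with no isomorphisms and no extensions between them. This makes $B_x$ decomposable, a contradiction. ∎

**Proposition 5.2.** *Let $B$ be a moving family of bricks in $\mathcal A$. Apply Lemma 5.1 with $\mathcal V=\mathcal W(B)$.*

(a) *Every $L_i$ is primitive.*

(b) *The isomorphism class of $L_{1,x}$ determines those of all $L_{j,x}$ up to finitely many possibilities.*

*Proof.* Base change does not alter $\mathcal W(B)$. The family $L_1$ is moving, because a fixed object of $\mathcal W(B)$ has no nonzero map to a general $B_x$.

Suppose $L_j$ is moving and $S$ is any simple object of $\mathcal W(B)$. Non-isomorphic simple objects are orthogonal, so $S\in\mathcal W(L_j)$. Proposition 3.1(a), applied to $L_j$, gives
$$\operatorname{Ext}^1(S,L_{j,x})=0=\operatorname{Ext}^1(L_{j,x},S)\quad\text{for general }x.\tag{2}$$
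So no edge joins a moving family to a non-moving one. By connectedness, all $L_i$ are moving.

(a) Put $L=L_i$. Its members lie in $\mathcal W(B)$, so some $B_{x_0}$ is orthogonal to some member of $L$. By semicontinuity, $B_{x_0}\in\mathcal W(L)$.

Apply Lemma 5.1 to $L$ and $\mathcal W(L)$, and let $N_y\subseteq L_y$ be the first factor. As above, $N$ is moving. So for general $y$, the object $N_y$ is not a composition factor of $B_{x_0}$ in $\mathcal W(L)$. It is then orthogonal to $B_{x_0}$, which shows $N_y\in\mathcal W(B)$. Since $L_y$ is simple in $\mathcal W(B)$, we get $N_y=L_y$. Thus $L$ is primitive.

(b) Let $d_j=\dim L_{j,x}$, and let $Z_j$ be the closure of $\mathrm{GL}_{d_j}\cdot L_j(X)$ in $\operatorname{brick}_{d_j}(A)$. By (a) and Proposition 4.1, $Z_j$ is irreducible of dimension $d_j^2$. So each proper closed invariant subset of $Z_j$ is a finite union of orbits.

By (2), a fixed simple object $S$ of $\mathcal W(B)$ therefore has nonzero extensions with only finitely many isomorphism classes in $L_j$. Hence, along any edge from $i$ to $j$, the class of $L_{i,x}$ leaves finitely many possibilities for $L_{j,x}$. Connectedness finishes the proof. ∎

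**Theorem 5.3.** *Every family $B$ of bricks of length $\ell$ in $\mathcal A$ satisfies $p(B)\le\log_2\ell$.*

*Proof.* We use induction on $\ell$, for all finite $\mathcal S$ at once. If $B$ is not moving, then $p(B)=0$. This covers $\ell=1$.

Let $B$ be moving, and take $L_1,\dots,L_s$ as in Proposition 5.2. Each $L_i$ is moving, and $\mathcal A$ has finitely many simple objects. So a general $L_{i,x}$ has length at least two in $\mathcal A$. Thus $s\le\ell/2$.

Choose an irreducible curve $T\subseteq X$ on which $L_1$ is moving. The orbits met by $L_1(T)$ form a dense constructible subset of $Z_1$, which omits only finitely many orbits. After shrinking $X$, every $L_{1,x}$ is therefore isomorphic to some $L_{1,z}$ with $z\in T$. Put
$$R=\{(z,B_x):z\in T,\ x\in X,\ L_{1,z}\cong L_{1,x}\}.$$

By Proposition 5.2(b), the fibre $R_z$ consists of bricks of length $s$ in $\operatorname{Filt}\mathcal S_z$, for a finite set $\mathcal S_z$ of simple objects of $\mathcal W(B)$. The constructible set $R_z$ is a finite union of families, so $p(R_z)\le\log_2s$ by induction. Now (P1) gives
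$$p(B)\le1+\log_2s\le\log_2\ell.\qquad∎$$

**Proof of Theorem A.** If $A$ is not strictly wild, apply Theorem 5.3 with $\mathcal A=\operatorname{mod}A$. The length of a module is at most its dimension, so $b_A(d)\le\log_2 d$.

Suppose $A$ is strictly wild, with a bimodule of rank $m$. The simple $k\langle x,y\rangle$-module structures on $k^n$ form a variety of dimension $2n^2$, with orbits of dimension $n^2-1$. Their images are bricks of dimension $mn$. By (P2), $b_A(mn)\ge n^2+1$. For large $n$ this exceeds $\log_2(mn)$, so the two alternatives exclude each other. ∎

**Remark.** Theorem A extends to the possibly infinite-dimensional algebras $\Lambda=k\langle\!\langle Q\rangle\!\rangle/I$ of [CLS]. A nilpotent representation of dimension $d$ is killed by all paths of length $d$. Hence either $b_\Lambda(d)\le\log_2d$ for all $d$, or some finite-dimensional truncation of $\Lambda$ is strictly wild.

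## 6. Sharpness: proof of Theorem B

Fix $q\in k\setminus\{0,1\}$. Let $\Lambda$ be an algebra with orthogonal idempotents $e_1+e_2=1$ such that $e_1\Lambda e_2=0$ and both $e_i\Lambda e_i$ are local. Its radical is
$$\mathfrak m=\rho_1\oplus J\oplus\rho_2,\qquad\rho_i=\operatorname{rad}(e_i\Lambda e_i),\quad J=e_2\Lambda e_1.$$
The subalgebra $R=k1\oplus\mathfrak m$ is local. Conjugation by $e_1+qe_2$ is an automorphism $\sigma$ of $R$. It fixes $\rho_1$ and $\rho_2$ pointwise and multiplies $J$ by $q$.

Let $\Lambda^+$ be the algebra whose modules are the quadruples $(V,W,a,b)$, where $V,W$ are $R$-modules and $a,b:V\to W$ are linear maps with
$$ar=ra,\qquad br=\sigma(r)b\qquad(r\in R).$$
This is a triangular matrix algebra with diagonal entries $R,R$ and off-diagonal entry $Ra\oplus Rb$. It satisfies the same hypotheses as $\Lambda$, and $\dim\Lambda^+=4(\dim\Lambda-1)$.

For a $\Lambda$-module $N$ and $\lambda\in k^*$, put
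$$F_\lambda N=\bigl(N,\,N,\,1,\,\lambda(e_1+qe_2)\bigr).$$
Since $R$ and $e_1+qe_2$ generate $\Lambda$, each functor $F_\lambda$ is fully faithful.

**Proposition 6.1.** *Every brick over $\Lambda^+$ is either a Kronecker brick killed by $\mathfrak m$, or isomorphic to $F_\lambda N$ for some $\lambda\in k^*$ and some $\Lambda$-brick $N$.*

*Proof.* Let $M=(V,W,a,b)$ be a brick with $\mathfrak mM\ne0$. Then no nonzero endomorphism of $M$ has image killed by $\mathfrak m$.

**Step 1. The maps $a$ and $b$ are invertible.**

Let $P_i$ and $I_i$ be the indecomposable Kronecker modules of dimension vectors $(i,i+1)$ and $(i+1,i)$. Consider the ordered classes
$$\operatorname{add}P_0<\operatorname{add}P_1<\dots<\{\text{regular modules}\}<\dots<\operatorname{add}I_1<\operatorname{add}I_0.$$
We use three standard facts about Kronecker modules.

- Each class is closed under kernels, cokernels and rescaling of $b$ by $k^*$.
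- There are no nonzero maps from a later class to an earlier one.
- If $X,Y$ are indecomposable and the class of $X$ is not later than that of $Y$, then $\operatorname{Hom}(X,Y)\ne0$, unless $X,Y$ are regular and in different tubes, or $(X,Y)=(P_0,I_0)$.

Each element of $\rho_1$, $J$ or $\rho_2$ acts as a Kronecker morphism from $M$ to a rescaling of $M$. Hence the sum of the Kronecker summands of $M$ in the last class that occurs is $R$-stable. The part of this sum killed by $\mathfrak m$ is nonzero, and it is the kernel of a morphism within that class.

So $M$ has a submodule $Y$, killed by $\mathfrak m$, which is an indecomposable Kronecker module in the last class. Dually, it has such a quotient $X$ in the first class. A nonzero map $X\to Y$ would give a forbidden endomorphism of $M$. Hence $\operatorname{Hom}(X,Y)=0$.

If $Y=I_0$, then $V\ne0$. So $I_0$ is also a quotient of $M$, which again gives a forbidden endomorphism. Therefore $X$ and $Y$ are regular, and so is the Kronecker module $M$.

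Split $M$ into three parts: the tube where $a$ is singular, the tube where $b$ is singular, and the rest. Rescaling preserves these three types, so this is a decomposition over $\Lambda^+$. Only one part is nonzero. It is not one of the first two, since $X$ and $Y$ would then lie in the same tube. This proves Step 1.

**Step 2. The operator $a^{-1}b$ is diagonalizable.**

Identify $W$ with $V$ by $a$. Now $V$ is an $R$-module with an invertible operator $b$ satisfying $br=\sigma(r)b$. The generalized eigenspaces $V_\lambda$ of $b$ satisfy
$$\rho_iV_\lambda\subseteq V_\lambda,\qquad JV_\lambda\subseteq V_{q\lambda}.$$
So the semisimple part $b_s$ also satisfies $b_sr=\sigma(r)b_s$. Then $b_s^{-1}b$ is a unipotent endomorphism of the brick $M$, and hence $b=b_s$.

**Step 3. Only two eigenvalues occur.**

Let $k_\lambda$ be the one-dimensional $R$-module with $b=\lambda$. It cannot be both a submodule and a quotient of $(V,b)$. Put $\mathfrak a=\rho_1+J$ and $\mathfrak c=J+\rho_2$. These are ideals of $R$ with $\mathfrak a\mathfrak c=0$.

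If $(\mathfrak cV)_\lambda\ne0$, then $k_\lambda$ is a submodule. Indeed, this space is killed by $\mathfrak a$ and is stable under the nilpotent algebra $\rho_2$.

If $\mathfrak aV_\lambda\ne0$, then $k_\lambda$ is a quotient. Otherwise $V_\lambda=\rho_1V_\lambda+(\mathfrak cV)_\lambda$. This gives $\rho_1V_\lambda=\rho_1^2V_\lambda$, so $\rho_1V_\lambda=0$. Then $V_\lambda\subseteq\mathfrak cV$, and $\mathfrak aV_\lambda=0$.

Consequently,
$$\text{for each }\lambda,\qquad\mathfrak aV_\lambda=0\quad\text{or}\quad(\mathfrak cV)_\lambda=0.\tag{3}$$

If $JV=0$, then $V$ is a single eigenspace and a brick over the local algebra $R$. This forces $\dim V=1$, contrary to $\mathfrak mM\ne0$. So $JV_\lambda\ne0$ for some $\lambda$.

By (3), $(\mathfrak cV)_\lambda=0$ and $\mathfrak aV_{q\lambda}=0$. Hence $V_\lambda\oplus V_{q\lambda}$ is a direct summand of $(V,b)$, and so equals $V$. Letting $e_1,e_2$ act as the projections onto $V_\lambda,V_{q\lambda}$ makes $V$ a $\Lambda$-module $N$ with $M\cong F_\lambda N$. It is a brick because $F_\lambda$ is fully faithful. ∎

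**Proof of Theorem B.** The isomorphism class of $F_\lambda N$ determines $\lambda$ up to two choices, because $\lambda$ or $q\lambda$ equals any given eigenvalue of $a^{-1}b$. Given $\lambda$, it determines the class of $N$.

The Kronecker bricks form a finite set in each odd dimension and a $\mathbb P^1$-family in dimension two, and there are no others. So Proposition 6.1 and (P2), applied to $k^*\times\operatorname{brick}_d(\Lambda)$, give
$$b_{\Lambda^+}(2d)=b_\Lambda(d)+1,\qquad b_{\Lambda^+}(2d-1)=0\qquad(d\ge1).$$

Put $A_0=k\times k$ and $A_{n+1}=A_n^+$. By induction, $\max_db_{A_n}(d)=b_{A_n}(2^n)=n$. Since $b_{A_n}$ is bounded, $A_n$ is not strictly wild. For $n\ge2$ it is not brick-tame. Finally, $A_1$ is the Kronecker algebra, so $\dim A_2=4\cdot3=12$. ∎

**Example.** For $A_2$ we have $R=k[x,y]/(x,y)^2$, with $\sigma(x)=qx$ and $\sigma(y)=qy$. The two-parameter family of bricks is
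$$V=W=k^2,\quad a=1,\quad b=\begin{pmatrix}\lambda&0\\0&q\lambda\end{pmatrix},\quad x=\begin{pmatrix}0&0\\ \alpha&0\end{pmatrix},\quad y=\begin{pmatrix}0&0\\ \beta&0\end{pmatrix},$$
where $(\lambda,[\alpha:\beta])\in k^*\times\mathbb P^1$.

## 7. Stable modules: proof of Theorem C

We may assume that $A$ is basic. A weight $\theta=[P_0]-[P_1]\in K_0(\operatorname{proj}A)$ acts on modules by $\theta(M)=\hom(P_0,M)-\hom(P_1,M)$. In this section $P_0,P_1$ denote projective $A$-modules.

A module $M$ is *$\theta$-semistable* if $\theta(M)=0$ and $\theta\le0$ on its submodules. These modules form a wide subcategory, whose simple objects are called *$\theta$-stable*. For each dimension vector, King [Ki] constructs a projective moduli space $\mathcal M$ of semistable modules. An open subset $\mathcal M^s$ is the geometric quotient of the stable locus. So $\dim\mathcal M^s$ is the value of $p$ on that locus.

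For $f\in H=\operatorname{Hom}(P_1,P_0)$, put
$$M_f=\operatorname{coker}f,\qquad N_f=\ker\nu f,\qquad E(f,M)=\operatorname{coker}\operatorname{Hom}(f,M),$$
where $\nu$ is the Nakayama functor. The space $E(f,M)$ is dual to $\operatorname{Hom}(M,N_f)$.

The algebra is *$E$-tame* if, for all $P_0,P_1$, we have $E(f,M_g)=0$ for general $(f,g)\in H^2$ [DF, AI]. Equivalently, the generic $E$-invariant $E(Z,Z)$ vanishes for every generically $\tau$-reduced component $Z$ [Pf, Lemma 6.2]. Up to duality, these are the strongly reduced components of [CLS].

Semi-invariants of quivers are spanned by determinants [DW, DZ]. With King's construction, this gives the following.

**(SI)** Given $\theta$ and a dimension vector, there are $m\ge1$ and $P_0,P_1$ with $[P_0]-[P_1]=m\theta$ such that the functions $\delta_f=\det\operatorname{Hom}(f,-)$, $f\in H$, are sections of an ample line bundle on $\mathcal M$ with no common zero.

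To obtain a single pair $P_0,P_1$, cover the semistable locus by finitely many nonvanishing sets of determinants. Then take direct powers of the presentations and add identity summands.

### If $A$ is not strictly wild, then (1) holds

Let $B$ be a moving family of $\theta$-stable modules. Apply Proposition 5.2 with $\mathcal A=\operatorname{mod}A$. By (SI), there is $f$ of weight $m\theta$ with $M_f\in\mathcal T$. Then $M_f/tM_f\in\mathcal W(B)$.

Each $L_i$ is a moving family of simple objects of $\mathcal W(B)$. So for general $x$,
$$\operatorname{Hom}(M_f,L_{i,x})=\operatorname{Hom}(M_f/tM_f,L_{i,x})=0.$$
Hence $\theta(L_{i,x})\le0$ for all $i$. These numbers sum to zero, so $\theta(L_{1,x})=0$. Stability gives $L_{1,x}=B_x$. Thus $B$ is primitive, and $p(B)=1$ by Proposition 4.1.

### (1) implies (2)

Fix $P_0,P_1$, and let $\theta=[P_0]-[P_1]$. We use a version for families of an incidence count in [MP2, §2].

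**Claim.** *Let $C\subseteq\operatorname{brick}_d(A)$ be constructible and $\mathrm{GL}_d$-invariant, with $\theta$ constant on $C$. If $\theta(C)+p(C)\le0$, then a general $M_f$ has no quotient in $C$.*

Consider the triples $(B,\pi,f)$ with $B\in C$, with $\pi:P_0\to B$ surjective, and with $\pi f=0$. Since $P_1$ is projective, the last equation imposes $\hom(P_1,B)$ independent linear conditions on $f$. So the triples form a set of dimension at most $\dim C+\theta(C)+\dim H$.

The group $\mathrm{GL}_d$ acts freely on the fibres of the projection to $H$. So the image has dimension at most $\dim H+\theta(C)+p(C)-1$. This proves the Claim.

Suppose $M_f$ has a quotient with $\theta<0$. Among its nonzero quotients with $\theta(B)/\dim B$ minimal, choose $B$ of least dimension. Then $\theta(B)\le-1$, and $B$ is stable for the weight $(\dim B)\theta-\theta(B)[A]$. Only finitely many dimension vectors can occur, and by (1) each of the corresponding stable loci has $p\le1$.

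By the Claim, for general $f$ all quotients of $M_f$ therefore have $\theta\ge0$. Condition (1) also holds for $A^{\mathrm{op}}$. Dually, for general $f$ all submodules of $N_f$ have $\theta\le0$.

Fix such an $f$. The sum $U$ of all semistable submodules of $N_f$ is semistable. Let $g$ be general, and suppose there is a nonzero map $M_g\to N_f$. Its image has $\theta=0$, so it is a semistable submodule of $U$. Then $M_g$ maps onto one of the finitely many stable composition factors of $U$. This contradicts the Claim, applied to their orbits, which have $\theta=p=0$. Hence $E(f,M_g)=0$.

### (2) implies (3)

Let $Y$ be a positive-dimensional component of $\mathcal M^s$, with closure $\overline Y\subseteq\mathcal M$. Take $H$ as in (SI), and let $D_f\subseteq\overline Y$ be the zero set of $\delta_f$.

For general $f$, the section $\delta_f$ does not vanish identically on $\overline Y$ or on any component of $\overline Y\setminus Y$. By ampleness, $D_f$ is nonempty. It has pure codimension one, so $D_f\cap Y$ is dense in $D_f$.

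By $E$-tameness, for general $f$ there is $g$ with $E(g,M_f)=0$. Then $E(g,-)$ vanishes on all quotients of $M_f$, so these quotients have $\theta\ge0$.

Let $B_1,\dots,B_n$ represent distinct points of $D_f\cap Y$. There is a map $M_f\to\bigoplus B_i$ with all components nonzero. Its image has $\theta=0$ and so is semistable. Therefore the map is surjective. It follows that $D_f\cap Y$ is finite, and $\dim Y=1$.

It remains to prove rationality. Choose a dense open set $H^0\subseteq H$ on which the above statements hold and $D_f$ consists of a constant number $n\ge1$ of smooth points of $Y$. Let $Z$ be the irreducible variety of stable modules lying over $Y$. Consider the tuples
$$(B_1,\dots,B_n,\pi,f),\qquad B_i\in Z,\quad\pi:P_0\twoheadrightarrow\textstyle\bigoplus B_i,\quad\pi f=0.$$
They form a vector bundle over an open subset of a vector bundle over $Z^n$. The open part where $f\in H^0$ and the $B_i$ are pairwise non-isomorphic is nonempty, by the previous paragraph. So it dominates $Z^n$. Thus a general $n$-tuple of points of $Y$ is the whole zero set of some $\delta_f$.

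Let $C$ be the normalization of $\overline Y$, and $\mathcal L$ the pullback of the ample bundle. For general $(y_i)\in C^n$ we have shown that
$$\mathcal O_C\Bigl(\sum e_iy_i\Bigr)\cong\mathcal L$$
for some positive integers $e_i$. There are finitely many possible vectors $(e_i)$, and each defines a closed condition on $C^n$. So one vector works for all tuples.

Varying $y_1$ shows that $e_1(y-y')$ is principal for all $y,y'\in C$. The Jacobian of $C$ is therefore killed by $e_1$, so it is zero and $C\cong\mathbb P^1$.

Finally, (3) implies (1) trivially. ∎

**Two questions not settled here.** Is $b_A$ bounded for each fixed algebra $A$ that is not strictly wild? Can an $E$-tame algebra be strictly wild?
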